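\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theointro}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calO}{\mathcal O}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator*{\avg}{avg}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Almost all non-archimedean Kakeya sets have the same size,\\
and none is smaller than $|\log\varepsilon|^{1-d}$}
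\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a non-archimedean local field. Caruso computed the mean measure of the $\varepsilon$-neighbourhood of a random Kakeya set in $K^d$. We show that his asymptotic formula holds almost surely and that the rescaled fluctuations converge. We also prove that, for \emph{every} Besicovitch set, this measure is at least of order $|\log\varepsilon|^{-(d-1)}$, with the best possible exponent and leading constant; earlier bounds had exponent $d$. This follows from a Kakeya maximal inequality with exact constant, which also gives an integral test for the Hausdorff measures of Besicovitch sets.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents
\bigskip

A Besicovitch set in $\R^d$ contains a unit segment in each direction. Such a set can be Lebesgue null, and the Kakeya conjecture predicts that its dimension is nevertheless $d$. This is classical for $d=2$ and is a theorem of Wang and Zahl \cite{WZ} for $d=3$. A finer question is how fast the volume of the $\varepsilon$-neighbourhood can decay. In the plane the answer is $|\log\varepsilon|^{-1}$ (see \cite{Keich}). In $\R^d$ the rate $|\log\varepsilon|^{-(d-1)}$ is attained \cite{FS,Altaf}, and it is expected to be optimal \cite{FS}.

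Over finite fields the problem was solved by Dvir \cite{Dvir}, and the constant was sharpened in \cite{DKSS,BC}. Ellenberg, Oberlin and Tao \cite{EOT} proposed to study it over a non-archimedean local field $K$, where null Besicovitch sets exist again \cite{DH,Fraser}. Write $q$ for the cardinality of the residue field and $\varepsilon=q^{-n}$. The Kakeya conjecture was proved by Arsovski \cite{Ars} for $\Q_p$ and by Salvatore \cite{Sal} for $\F_q((t))$. In dimension $d\geq3$, the best lower bounds we know for the measure of the $q^{-n}$-neighbourhood have order $n^{-d}$; over $\Q_p$, Dhar \cite{Dhar1} obtains $(2(n+\lceil\log_pd\rceil))^{-d}$. The smallest known examples, also in \cite{Dhar1}, have order $n^{-(d-1)}$.

Caruso \cite{Car} took a probabilistic approach. He put a natural probability measure on a family of Kakeya sets and computed the mean of the measure $X_n$ of their $q^{-n}$-neighbourhoods. It has order $1/n$, so almost all of these sets are null. He asked whether $X_n$ has a limit law after renormalization, and what can be said about its minimum. We answer both questions, for every $K$ and every $d\geq2$.

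\begin{theointro}[\emph{cf.} Corollary~\ref{cor:as}]\label{intro:as}
Almost surely,
\[
X_n\sim\frac{2(q^d-1)}{(q-1)(q^{d-1}-1)}\cdot\frac1n .
\]
Moreover $n^\kappa(X_n-\E[X_n])$ converges almost surely and in $L^2$ to a non-constant random variable, where $\kappa=3$ if $d=2$ and $\kappa=2$ if $d\geq3$.
\end{theointro}

\begin{theointro}[\emph{cf.} Theorem~\ref{theo:min}]\label{intro:min}
For all $n\geq1$, the $q^{-n}$-neighbourhood of any Besicovitch set in $K^d$ has measure at least
\[
\frac{1+q+\cdots+q^{d-1}}{\big((q-1)n+q+1\big)^{d-1}} .
\]
The minimum of $X_n$ is within a bounded factor of this bound for all $n$, and within a factor $1+O(1/n)$ for infinitely many $n$.
\end{theointro}

For $d=2$ this lower bound is the one proved in \cite{Car}. For $d\geq3$ it closes the gap between $n^{-d}$ and $n^{-(d-1)}$. It is a consequence of the following optimal form of the Kakeya maximal inequality.

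\begin{theointro}[\emph{cf.} Theorem~\ref{theo:max}]\label{intro:max}
On the affine chart of directions $[1:a_2:\cdots:a_d]$ with $|a_j|\leq1$, the $L^d$ norm of the Kakeya maximal operator at scale $q^{-n}$ is exactly
\[
\Big(1+\frac{q-1}{q}\,n\Big)^{(d-1)/d}.
\]
\end{theointro}

The $d$-th power of this norm was known to be $O(n^{d+2})$ over $\F_q((t))$ \cite{Sal}, and Dhar \cite{Dhar2} has the bound $O(n^d)$ over $\Q_p$ for integer-valued functions of controlled size. For $n=1$, Theorem~\ref{intro:max} contains the finite field theorem of Bukh and Chao \cite{BC}, whose maximal version is announced in a footnote of \cite{Dhar2}. We also deduce exactly which Hausdorff measures can vanish on a Besicovitch set (Theorem~\ref{theo:gauge}).

Our proofs owe much to earlier work. The idea of applying the polynomial method to roots of unity and then reducing modulo the maximal ideal is Arsovski's. The use of Lubin--Tate torsion points is Salvatore's. Multiplicities come from \cite{DKSS,Dhar1} and the averaging argument of \S\ref{ssec:avg} from \cite{Dhar2}. One coordinate already plays a special role in \cite{BC}, and our small sets are a variant of those of \cite[\S6]{Dhar1}. What is new is a family of valuations that records all transverse derivatives along a line, together with an asymptotically exact count of the conditions they impose. This count interpolates in only $d-1$ variables, and it lets the multiplicities tend to infinity at no cost. On the probabilistic side, the closest result is the almost sure first-order asymptotics of Chang, Shmerkin and Suomala \cite{CSS} for the Favard length of random Cantor sets. Like them, and like Peres and Solomyak \cite{PS}, we rely on critical branching processes.

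Section~\ref{sec:results} gives the definitions and the precise statements. Section~\ref{sec:algebraic} reduces the maximal inequality to three propositions about power series. Section~\ref{sec:proofs} contains the proofs, and Section~\ref{sec:numeric} compares our variance formula with Caruso's simulations. An appendix recalls what we need from Lubin--Tate theory.

\section{The size of non-archimedean Kakeya sets}\label{sec:results}

\subsection{Besicovitch sets and random Kakeya sets}

Let $R$ be the ring of integers of $K$, $\pi$ a uniformizer and $k$ the residue field. Put $R_n=R/\pi^nR$ and fix a set $S\subset R$ of representatives of $k$. We normalize $|x|=q^{-\val(x)}$, give $K^d$ the sup norm, and write $\mu$ for the Haar measures with $\mu(R)=\mu(R^d)=1$. The following constants appear throughout:
\[
A=q^{d-1},\qquad P=1+q+\cdots+q^{d-1},\qquad \Theta=\frac PA,\qquad \gamma_n=1+\frac{q-1}q\,n .
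\]

We identify a direction $a\in\PP=\PP^{d-1}(K)$ with its representative in $R^d$ whose first invertible coordinate equals $1$. The index of this coordinate is the \emph{pivot} of $a$, and $U_i$ is the set of directions with pivot $i$. The distance on $\PP$ is $\|a-a'\|$. Its balls of radius $q^{-n}$, $n\geq1$, are the $PA^{n-1}$ points of $\PP^{d-1}(R_n)$. Averages over directions, written $\avg$, give the same weight to all these balls.

A \emph{Besicovitch set} is a subset of $K^d$ containing a segment $b+Ra$ for each $a\in\PP$. Following \cite{Car}, let $\Omega$ be the compact group of $1$-Lipschitz maps $f:\PP\to R^d$, with its Haar probability measure, and put
\[
N(f)=\bigcup_{a\in\PP}\big(f(a)+Ra\big),\qquad X_n(f)=\mu\big(N(f)+\pi^nR^d\big).
\]
By \cite[\S1.3]{Car}, a random $f$ can be written $f=\sum_{j\geq1}\pi^{j-1}g_j$ with $g_j:\PP^{d-1}(R_j)\to S^d$, all the values $g_j(a)$ being independent and uniform.

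\subsection{Size of a typical Kakeya set}

Define $u_0=1$ and $u_{n+1}=1-(1-u_n/A)^A$. The main results of \cite[\S1.4]{Car} are
\begin{equation}\label{eq:caruso}
\E[X_n]=1-(1-u_n)^\Theta,\qquad u_n\sim\frac{2A}{(A-1)\,n}.
\end{equation}

\begin{theo}\label{theo:law}
Let $\kappa=3$ if $d=2$ and $\kappa=2$ if $d\geq3$. There is a centred, non-constant $W\in L^2(\Omega)$ such that
\[
\Big\|\frac{X_n-\E[X_n]}{u_n^\kappa}-W\Big\|_{L^2(\Omega)}=O\Big(\frac1n\Big).
\]
When $d\geq3$, we have $\displaystyle\Var W=\frac{\Theta^2(1-q^{2-d})}{2(q^d-1)}$.
\end{theo}

\begin{cor}\label{cor:as}
Almost surely, $X_n=1-(1-u_n)^\Theta+(W+o(1))\,u_n^\kappa$.
\end{cor}

\begin{proof}
The squares of the norms in Theorem~\ref{theo:law} are summable, so the convergence holds almost surely.
\end{proof}

Together with \eqref{eq:caruso}, these two statements give Theorem~\ref{intro:as}.

\subsection{Size of the smallest Besicovitch sets}

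A \emph{tube} of direction $a$ and radius $q^{-n}$ is a set $b+Ra+\pi^nR^d$; its measure is $A^{-n}$. For $\phi\in L^d(K^d)$, let $M_n\phi(a)$ be the supremum of the means of $|\phi|$ over these tubes. For $U=U_1$ or $U=\PP$, let $C_n(U)$ be the best constant in the inequality
\[
\avg_{a\in U}\,M_n\phi(a)^d\leq C_n(U)\int_{K^d}|\phi|^d\,d\mu .
\]

\begin{theo}\label{theo:max}
For all $n\geq1$,
\[
C_n(U_1)=\gamma_n^{d-1}\qquad\text{and}\qquad
\frac{\gamma_n^{d-1}}\Theta\leq C_n(\PP)\leq\frac{(\gamma_n+q^{-1})^{d-1}}\Theta .
\]
\end{theo}

\begin{theo}\label{theo:min}
For every Besicovitch set $B\subset K^d$ and every $n\geq1$,
\[
\mu(B+\pi^nR^d)\geq\frac P{((q-1)n+q+1)^{d-1}} .
\]
Conversely, $\min_\Omega X_n\leq AP/((q-1)n+1)^{d-1}$ for all $n\geq 1$, and the factor $A$ can be omitted when $n=1+q+\cdots+q^s$. In particular
\[
\liminf_{n\to\infty}\;n^{d-1}\min_\Omega X_n=\frac{q^d-1}{(q-1)^d}.
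\]
\end{theo}

So a random Kakeya set has the smallest possible order of magnitude only when $d=2$. Two questions about constants remain open. We do not know whether the lower limit above is a limit, and for $d\geq3$ we determine $C_n(\PP)$ only up to a factor $1+O(1/n)$.

\paragraph{Hausdorff measures.}
Let $w=(w_n)$ be a nondecreasing sequence of positive numbers. Give a ball of radius $q^{-n}$ the cost $w_nq^{-nd}$. Let $\mathcal H^w(B)$ be the limit, as $n_0\to\infty$, of the infimal total cost of a countable cover of $B$ by balls of radius at most $q^{-n_0}$.

\begin{theo}\label{theo:gauge}
If $\sum_nw_n^{-1/(d-1)}$ converges, then $\mathcal H^w(B)=\infty$ for every Besicovitch set $B$. If it diverges, then $\mathcal H^w(N(f))=0$ for some $f\in\Omega$.
\end{theo}

For instance, the measure with gauge $r^d(\log\frac1r)^{d-1}(\log\log\frac1r)^\beta$, $\beta\geq0$, is positive on all Besicovitch sets if and only if $\beta>d-1$. See \cite{Keich,CYZ} for the corresponding problem in the real plane.

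\section{Algebraic reformulation}\label{sec:algebraic}

Until the end of \S\ref{ssec:count} we fix $n\geq1$ and put $Q=q^n$. We view $U_i$ and $\PP$ as finite sets, through their images in $\PP^{d-1}(R_n)$. The letter $U$ stands for $U_1$ or $\PP$.

\subsection{Valuations attached to directions}

Let $F$ and $[c]$, for $c\in R$, be the Lubin--Tate power series of Appendix~\ref{app}. A bar denotes reduction to the residue field. We recall there that
\begin{equation}\label{eq:ord}
\ord_T\big(\overline{[c]}(T)-\overline{[c']}(T)\big)=q^{\val(c-c')}.
\end{equation}
To a vector $a\in R^d$ of norm $1$ we attach the formal arc $\xi_a(T)=\big(\overline{[a_1]}(T),\dots,\overline{[a_d]}(T)\big)$. Let $Y=(Y_1,\dots,Y_d)$ and $H=(H_1,\dots,H_d)$ be variables, and give the monomial $T^eH^\beta$ the weight $e+Q|\beta|$. For $G\in k[[Y]]$, define
\[
\nu_a(G)=\text{the least weight of a monomial occurring in }G\big(\xi_a(T)+H\big),
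\]
with $\nu_a(0)=\infty$.

\begin{lem}\label{lem:inv}
(a) The function $\nu_a$ depends only on the class of $a$ in $\PP^{d-1}(R_n)$.

(b) For each $\sigma\in\GL_d(R)$ there is a $k$-linear automorphism $\sigma^*$ of $k[[Y]]$ such that $\nu_a(\sigma^*G)=\nu_{\sigma a}(G)$ for all $a$ and $G$.
\end{lem}

\begin{proof}
Replacing $T$ by a series of weight at least $1$, or each $H_j$ by a series of weight at least $Q$, cannot lower the weight.

(a) If $a'\equiv a\pmod{\pi^n}$, then $\xi_{a'}\equiv\xi_a\pmod{T^Q}$ by \eqref{eq:ord}. If $a'=ca$ with $c$ a unit, then $\xi_{a'}=\xi_a\circ\overline{[c]}$. In both cases $\nu_{a'}\geq\nu_a$, and equality follows by symmetry.

(b) Let $[\sigma](Y)$ be the $d$-tuple whose $i$-th entry is the sum, for the law $\overline F$, of the series $\overline{[\sigma_{ij}]}(Y_j)$. Put $\sigma^*G=G\circ[\sigma]$. This map has inverse $(\sigma^{-1})^*$. We have $[\sigma](\xi_a+H)=\xi_{\sigma a}+H'$, where the entries of $H'$ lie in the ideal generated by the $H_j$. Hence $\nu_a(\sigma^*G)\geq\nu_{\sigma a}(G)$. Applying this to $\sigma^{-1}$ gives equality.
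\end{proof}

For a function $h:U\to\N$, define
\[
J(h)=\{G\in k[[Y]]:\nu_a(G)\geq h(a)\text{ for all }a\in U\}.
\]
This subspace contains every series of order at least $\max h$. So it has finite codimension, and the quotient is spanned by monomials. When $h$ is a constant $\ell$, we write $J(\ell)$.

\subsection{Reformulation of the maximal inequality}

Put $\Gamma=\gamma_n^{d-1}$ if $U=U_1$, and $\Gamma=(\gamma_n+q^{-1})^{d-1}/\Theta$ if $U=\PP$. The next three propositions are proved in \S\S\ref{ssec:spec}--\ref{ssec:count}.

\begin{prop}\label{prop:spec}
Let $m:R_n^d\to\N$, and put $h(a)=\max_{b\in R_n^d}\sum_{t\in R_n}m(b+ta)$. Then
\[
\codim J(h)\leq\sum_{x\in R_n^d}\binom{m(x)+d-1}d .
\]
\end{prop}

\begin{prop}\label{prop:avg}
For any $h:U\to\N$, we have $\codim J(h)\geq\avg_{a\in U}\codim J(h(a))$.
\end{prop}

\begin{prop}\label{prop:count}
For any $\ell\in\N$, we have $\codim J(\ell)\geq\ell^d/(d!\,\Gamma)$.
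\end{prop}

\begin{proof}[Proof of Theorem~\ref{theo:max}]
\emph{Upper bounds.} Replace $\phi$ by the means of $|\phi|$ on balls of radius $q^{-n}$. This preserves $M_n\phi$ and does not increase the norm. Next, replace $\phi$ by the function $x\mapsto(\sum_c\phi(x+c)^d)^{1/d}$ on $R^d$, where $c$ runs over representatives of $K^d/R^d$. This preserves the norm. It does not decrease $M_n\phi$, because each tube lies in one coset of $R^d$. We may therefore regard $\phi$ as a nonnegative function on $R_n^d$.

Take $m=\lceil\Lambda\phi\rceil$ with $\Lambda>0$. The function $h$ of Proposition~\ref{prop:spec} satisfies $h\geq\Lambda Q\,M_n\phi$, so the three propositions give
\[
\frac{(\Lambda Q)^d}{d!\,\Gamma}\avg_{a\in U}M_n\phi(a)^d\leq\sum_x\binom{m(x)+d-1}d
=\frac{(\Lambda Q)^d}{d!}\Big(\int\phi^d\,d\mu+o(1)\Big)
\]
as $\Lambda\to\infty$. Hence $C_n(U)\leq\Gamma$.

\emph{Lower bounds.} Let $\phi(x)=1/\max(\|x\|,q^{-n})$ on $R^d$, and $\phi=0$ elsewhere. Its mean on a tube through the origin is $\int_R\max(|t|,q^{-n})^{-1}dt=\gamma_n$. Also $\int\phi^d=1+n(1-q^{-d})\leq\Theta\gamma_n$. This gives the lower bound for $C_n(\PP)$. Now restrict $\phi$ to the set where $\|x\|\leq\max(|x_1|,q^{-n})$. This set contains the tubes through the origin with direction in $U_1$, and $\int\phi^d$ becomes $\gamma_n$. Hence $C_n(U_1)\geq\gamma_n^{d-1}$.
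\end{proof}

\section{Proofs}\label{sec:proofs}

We first prove the three propositions. We then construct small Kakeya sets and deduce Theorems~\ref{theo:min} and~\ref{theo:gauge}. The proof of Theorem~\ref{theo:law}, in \S\ref{ssec:law}, is independent of the rest.

\subsection{Specialization}\label{ssec:spec}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
Let $K_n$, $\calO_n$ and $\lambda:R_n\to\calO_n$ be as in Appendix~\ref{app}. We apply $\lambda$ to vectors coordinatewise. Vanishing to order $m(x)$ at $\lambda(x)$ amounts to $\binom{m(x)+d-1}d$ linear conditions on a polynomial. Suppose that $\codim J(h)$ exceeds the total number of these conditions, and choose monomials forming a basis of $k[[Y]]/J(h)$. Some nonzero $K_n$-linear combination $\tilde G$ of these monomials vanishes to order at least $m(x)$ at $\lambda(x)$, for every $x$. Scale it so that its coefficients lie in $\calO_n$ and one of them is a unit. Its reduction $G\in k[Y]$ does not belong to $J(h)$.

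Fix $a\in U$ and $b\in R_n^d$, and define $\zeta(T)\in\calO_n[[T]]^d$ by $\zeta_j(T)=F(\lambda(b_j),[a_j](T))$. The reduction of $\zeta$ is $\xi_a$, and $\zeta(\lambda(t))=\lambda(b+ta)$ for $t\in R_n$. Write
\[
\tilde G(\zeta(T)+H)=\sum_\beta\tilde G_\beta(T)H^\beta,\qquad\tilde G_\beta\in\calO_n[[T]].
\]
Each entry of $\zeta(T)-\lambda(b+ta)$ is divisible by $T-\lambda(t)$. Expanding $\tilde G$ at the point $\lambda(b+ta)$, we see that $T-\lambda(t)$ divides $\tilde G_\beta$ at least $m(b+ta)-|\beta|$ times.

The $Q$ elements $T-\lambda(t)$ are pairwise non-associated primes of $\calO_n[[T]]$, and each reduces to $T$. So the reduction of $\tilde G_\beta$ has order at least $\sum_tm(b+ta)-Q|\beta|$. This says that $\nu_a(G)\geq\sum_tm(b+ta)$. As $a$ and $b$ are arbitrary, $G\in J(h)$, a contradiction.
\end{proof}

\subsection{Averaging over directions}\label{ssec:avg}

\begin{proof}[Proof of Proposition~\ref{prop:avg}]
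Let $\mathcal G=\GL_d(R)$ if $U=\PP$. If $U=U_1$, let $\mathcal G$ be the group of shears $x\mapsto x+x_1c$, where $c\in R^d$ and $c_1=0$. In both cases $\mathcal G$ acts transitively on $U$.

Fix $\ell\in\N$ and put $V=J(\ell)/J(\ell+1)$. Let $V_a\subset V$ be the image of $\{G\in J(\ell):\nu_a(G)>\ell\}$. For $D\subset U$, let $\rho(D)$ be the codimension of $\bigcap_{a\in D}V_a$ in $V$. By Lemma~\ref{lem:inv}, $\rho(\sigma D)=\rho(D)$ for $\sigma\in\mathcal G$.

Since $\bigcap_{a\in U}V_a=0$, the dual of $V$ has a basis $(e_i)$ in which each $e_i$ vanishes on some $V_{a^{(i)}}$. Then $\rho(\sigma D)\geq\#\{i:a^{(i)}\in\sigma D\}$. Averaging over $\sigma$ gives
\[
\rho(D)\geq\frac{\#D}{\#U}\dim V .
\]
The image of $J(h)\cap J(\ell)$ in $V$ lies in $V_a$ whenever $h(a)>\ell$. Moreover $\codim J(h)$ is the sum over $\ell$ of the codimensions of these images. Therefore
\[
\codim J(h)\geq\sum_{\ell\geq0}\frac{\#\{a:h(a)>\ell\}}{\#U}\dim\frac{J(\ell)}{J(\ell+1)}
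=\avg_{a\in U}\codim J(h(a)).\qedhere
\]
\end{proof}

\subsection{Counting monomials}\label{ssec:count}

Let $G\in k[Y]$ be nonzero. Among its monomials $Y^\alpha$ of least total degree, take the one for which $(\alpha_d,\dots,\alpha_1)$ is lexicographically largest, and call $\alpha$ the \emph{initial exponent} of $G$. Put
\[
L_i(\alpha)=q\sum_{j<i}\alpha_j+\sum_{j>i}\alpha_j .
\]

\begin{lem}\label{lem:initial}
If $\nu_a(G)\geq\ell$ for all $a\in U_i$, then the initial exponent $\alpha$ of $G$ satisfies
$|\alpha|+(\gamma_n-1)L_i(\alpha)\geq\ell$.
\end{lem}

\begin{proof}
We compute the order of a divided difference of $G$ in two ways.

\emph{The nodes.} Number the elements of $S$ as $\omega_0,\dots,\omega_{q-1}$. For an integer $r=\sum_er_eq^e$ written in base $q$, put
\[
s_r=\sum_{e<n}\omega_{r_e}\pi^e,\qquad s'_r=\pi\sum_{e<n-1}\omega_{r_e}\pi^e .
\]
Choose pairwise distinct elements $z_0,z_1,\dots$ of an algebraic closure of $k$, and put
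\[
y_{j,r}=\overline{[s_r]}(T)+z_rT^Q\quad(j>i),\qquad y_{j,r}=\overline{[s'_r]}(T)+z_rT^Q\quad(j<i).
\]
These series have order at least $1$ if $j>i$, and at least $2$ if $j<i$. For $r\neq r'$, let $v$ be the largest integer such that $q^v$ divides $r-r'$. By \eqref{eq:ord}, the order of $y_{j,r}-y_{j,r'}$ is $q^{\min(v,n)}$ if $j>i$, and $q\cdot q^{\min(v,n-1)}$ if $j<i$.

For $0\leq r\leq\alpha_j$, define
\[
\Pi_{j,r}=\prod_{0\leq r'\leq\alpha_j,\ r'\neq r}(y_{j,r}-y_{j,r'}).
\]
At most $\alpha_j/q^e$ of the indices $r'$ in this product are congruent to $r$ modulo $q^e$. So, for $j>i$,
\[
\ord_T\Pi_{j,r}\leq\alpha_j+\sum_{e=1}^n(q^e-q^{e-1})\frac{\alpha_j}{q^e}=\gamma_n\alpha_j .
\]
In the same way, for $j<i$, we get $\ord_T\Pi_{j,r}\leq q\gamma_{n-1}\alpha_j=(1+q(\gamma_n-1))\alpha_j$.

\emph{The divided difference.} Define
\[
\delta(G)=\sum_{(r_j)}\frac{G(y_{1,r_1},\dots,y_{i-1,r_{i-1}},T,y_{i+1,r_{i+1}},\dots,y_{d,r_d})}{\prod_{j\neq i}\Pi_{j,r_j}},
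\]
where $0\leq r_j\leq\alpha_j$ for each $j\neq i$. Each numerator has the form $G(\xi_a(T)+zT^Q)$ with $a\in U_i$ and $z$ a constant vector, so its order is at least $\ell$. Hence
\begin{equation}\label{eq:dd}
\ord_T\delta(G)\geq\ell-\sum_{j\neq i}\alpha_j-(\gamma_n-1)L_i(\alpha).
\end{equation}

On the other hand, the classical formula for the divided differences of a power gives
\[
\delta(Y^\beta)=T^{\beta_i}\prod_{j\neq i}\mathsf h_{\beta_j-\alpha_j}(y_{j,0},\dots,y_{j,\alpha_j}).
\]
Here $\mathsf h_e$ is the complete homogeneous symmetric polynomial of degree $e$, and $\mathsf h_e=0$ for $e<0$. In particular $\delta(Y^\alpha)=T^{\alpha_i}$. Let $Y^\beta$ be a monomial of $G$ with $\delta(Y^\beta)\neq0$. Then $\beta_j\geq\alpha_j$ for all $j\neq i$, and
\[
\ord_T\delta(Y^\beta)\geq\alpha_i+(|\beta|-|\alpha|)+\sum_{j<i}(\beta_j-\alpha_j).
\]
The right side exceeds $\alpha_i$ unless $|\beta|=|\alpha|$ and $\beta_j=\alpha_j$ for $j<i$. In that case the maximality of $\alpha$ gives successively $\beta_d=\alpha_d,\dots,\beta_{i+1}=\alpha_{i+1}$, so $\beta=\alpha$. Thus $\ord_T\delta(G)=\alpha_i$, and \eqref{eq:dd} is the desired inequality.
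\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Let $\Sigma_i=\{\alpha\in\R_{\geq0}^d:|\alpha|+(\gamma_n-1)L_i(\alpha)<1\}$. Put $\Sigma=\Sigma_1$ if $U=U_1$, and $\Sigma=\bigcup_i\Sigma_i$ if $U=\PP$. By Lemma~\ref{lem:initial}, no nonzero polynomial in $J(\ell)$ has its initial exponent in $\ell\Sigma$. So the monomials with exponents in $\ell\Sigma$ are linearly independent modulo $J(\ell)$. The set $\ell\Sigma$ is stable under rounding coordinates down, so it contains at least $\ell^d\operatorname{vol}\Sigma$ lattice points. It remains to show that $d!\operatorname{vol}\Sigma\geq1/\Gamma$.

For $U=U_1$ this is an equality. For $U=\PP$, consider the cones $\mathcal C_i=\{\alpha\in\R_{\geq0}^d:L_i(\alpha)<\frac q{q+1}|\alpha|\}$. They are pairwise disjoint, because $L_i+q^{-1}L_{i'}\geq|\alpha|$ when $i<i'$. Use $x=|\alpha|$ and the $\alpha_j$, $j\neq i$, as coordinates; the Jacobian is $1$. The set $\Sigma_i\cap\mathcal C_i$ is then defined by $\alpha_j\geq0$ for $j\neq i$ and
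\[
L_i(\alpha)<\eta(x)=\min\Big(\frac{qx}{q+1},\frac{1-x}{\gamma_n-1}\Big),
\]
the condition $\alpha_i\geq0$ being automatic. On $[0,1]$, $\eta$ is a tent function of height $1/(\gamma_n+q^{-1})$. Hence
\[
\operatorname{vol}(\Sigma_i\cap\mathcal C_i)=\frac{q^{1-i}}{(d-1)!}\int_0^1\eta(x)^{d-1}dx=\frac{q^{1-i}}{d!\,(\gamma_n+q^{-1})^{d-1}} .
\]
We conclude by summing over $i$, since $\sum_{i=1}^dq^{1-i}=\Theta$.
\end{proof}

\subsection{Small Kakeya sets}

Let $(c_e)_{e\geq0}$ be a sequence in $R$. For $x=\sum_ex_e\pi^e$ with $x_e\in S$, put $b(x)=-\sum_ex_ec_e\pi^e$. For $a\in U_i$, define $f(a)\in R^d$ by
\[
f(a)_j=\pi\,b(a_j/\pi)\quad(j<i),\qquad f(a)_i=0,\qquad f(a)_j=b(a_j)\quad(j>i).
\]
The map $b$ is $1$-Lipschitz, and directions with different pivots are at distance $1$. So $f\in\Omega$. For $D\subset R$, put $N_D=\{f(a)+ta:a\in\PP,\ t\in D\}$.

\begin{lem}\label{lem:block}
Let $D\subset R$ be a ball of radius $q^{-r}$, let $s\geq\max(r,1)$ and let $e_0\geq0$. There are an integer $\ell\leq r+2q^{s-r}$ and a choice of $c_{e_0},\dots,c_{e_0+\ell-1}$ such that, whatever the other $c_e$,
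\[
\mu(N_D+\pi^nR^d)\leq\Theta\,\mu(D)\,A^{-s}\qquad\text{for all }n>e_0+\ell .
\]
If $D=R$, one can take $\ell=q+\cdots+q^s$.
\end{lem}

\begin{proof}
Consider the balls $D'\subsetneq R$ of radius at least $q^{-s}$ that meet $D$, and let $\ell$ be their number. It is as stated, and $\ell\geq s$. List these balls in postorder: each ball comes immediately after the block formed by all listed balls strictly contained in it. Number them starting from $e_0$, and choose $c_e$ in the ball numbered $e$.

Let $t\in D$, and let $e$ be the number of the ball of radius $q^{-s}$ around $t$. For $0\leq v<s$, the ball of radius $q^{v-s}$ around $t$ has number at least $e+v$, and it contains all the balls numbered between $e$ and its own number. Hence $\val(t-c_{e+v})\geq s-v$ for $0\leq v<s$, and $e+s\leq e_0+\ell<n$. In the sum
\[
tx+b(x)=\sum_{e'\geq0}x_{e'}\pi^{e'}(t-c_{e'}),
\]
all terms with $e'\geq e$ are therefore divisible by $\pi^{e+s}$. So $E_t=\{tx+b(x):x\in R\}$ is covered by $q^e$ balls of radius $q^{-e-s}$. The $q^{-n}$-neighbourhoods of $E_t$ and $\pi E_t$ thus have measure at most $q^{-s}$ and $q^{-s-1}$.

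Now let $y\in f(a)+ta+\pi^nR^d$ with $a\in U_i$ and $t\in D$. Then $y_i\equiv t\pmod{\pi^n}$, so $y_i\in D$ and we may assume $t=y_i$. The coordinate $y_j$ lies within $q^{-n}$ of $E_t$ if $j>i$, and of $\pi E_t$ if $j<i$. By Fubini's theorem, these points $y$ fill a measure at most $\mu(D)\,q^{1-i}A^{-s}$. Sum over $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:min}]
If $\phi$ is the indicator function of $B+\pi^nR^d$, then $M_n\phi=1$. Theorem~\ref{theo:max} gives the lower bound.

For the upper bound, let $s\geq0$ be the largest integer with $1+q+\cdots+q^s\leq n$. Lemma~\ref{lem:block} with $D=R$ and $e_0=0$ gives $\min X_n\leq\Theta A^{-s}=Pq^{-(s+1)(d-1)}$; for $s=0$ this is trivial. Finally $(q-1)n+1<q^{s+2}$, and $(q-1)n+1=q^{s+1}$ when $n=1+q+\cdots+q^s$.
\end{proof}

\begin{rem}
For directions in $U_1$, the proof of Lemma~\ref{lem:block} only needs $n\geq e_0+\ell$. When $n=q+\cdots+q^s$ we have $\gamma_n=q^s$. For these $n$, the least measure of a union of tubes of radius $q^{-n}$, one in each direction of $U_1$, is therefore exactly $\gamma_n^{-(d-1)}$.
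\end{rem}

\begin{proof}[Proof of Theorem~\ref{theo:gauge}]
Put $\delta_i=2^iw_{2^i}^{-1/(d-1)}$. By Cauchy condensation, $\sum\delta_i$ converges if and only if $\sum w_n^{-1/(d-1)}$ does.

\emph{Convergent case.} We group scales as in \cite{Keich}. Cover $B$ by balls of radii $q^{-n}$ with $n\geq2^I$, and let $E_i$ be the union of those with $2^i\leq n<2^{i+1}$. The mean of $\mathbf 1_{E_i}$ on a segment equals its mean on the tube of radius $q^{-2^{i+1}}$ around that segment. So $\sum_{i\geq I}M_{2^{i+1}}\mathbf 1_{E_i}\geq1$ on $\PP$. Theorem~\ref{theo:max} and the inequalities of Minkowski and H\"older give
\[
1\leq C\sum_{i\geq I}\big(2^{i(d-1)}\mu(E_i)\big)^{1/d}
\leq C\Big(\sum_{i\geq I}w_{2^i}\mu(E_i)\Big)^{1/d}\Big(\sum_{i\geq I}\delta_i\Big)^{(d-1)/d},
\]
with $C$ depending only on $d$. The first sum on the right is at most the cost of the cover, and the second tends to $0$ as $I\to\infty$. Hence $\mathcal H^w(B)=\infty$.

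\emph{Divergent case.} Keep only the indices $i\geq3$ with $\delta_i\geq2^{-i}$; the sum of the corresponding $\delta_i$ still diverges. Fix $\epsilon>0$, and allow implied constants to depend on it. Let $s_i$ be the least positive integer with $A^{s_i}\geq w_{2^i}/\epsilon$. Then $q^{s_i}=O(2^i/\delta_i)$, so $s_i=O(i)$. Let $r_i$ be the least nonnegative integer with $q^{s_i-r_i}\leq2^{i-3}$. Then $r_i\leq s_i$ and $q^{-r_i}\geq\min(1,2^{i-3}q^{-s_i-1})$, so $\sum q^{-r_i}=\infty$.

Take finitely many indices, as large as we wish, with $\sum q^{-r_i}\geq1$. Place disjoint balls $D_i$ of radii $q^{-r_i}$ in $R$, by decreasing radius, until they form a partition of $R$. Discard the unused indices. For large $i$ we have $r_i+2q^{s_i-r_i}<2^{i-1}$. We can thus apply Lemma~\ref{lem:block} to $D_i$ with $s=s_i$, $e_0=2^{i-1}$ and $n=2^i$, and the ranges of $e$ used for different $i$ are disjoint. This covers $N(f)=\bigcup N_{D_i}$ by balls of radii $q^{-2^i}$, at a total cost of at most
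\[
\sum_iw_{2^i}\,\Theta\,\mu(D_i)A^{-s_i}\leq\Theta\epsilon .
\]
Only finitely many $c_e$ have been specified. Repeating the construction for $\epsilon=1,\frac12,\frac13,\dots$ with ever larger indices gives $\mathcal H^w(N(f))=0$.
\end{proof}

\subsection{Fluctuations of a random Kakeya set}\label{ssec:law}

Let $\calF_j$ be the $\sigma$-algebra generated by $g_1,\dots,g_j$, with $\calF_0$ trivial. For $j\geq1$ and $a\in\PP^{d-1}(R_j)$, the tube $\tau_a=f(a)+Ra+\pi^jR^d$ is well defined and $\calF_j$-measurable. Put $Z_j=\sum_a\mathbf 1_{\tau_a}$, so that $X_n=\mu\{Z_n>0\}$ and $\int Z_j=\Theta$. All integrals are over $R^d$, and the constants $C$ do not depend on $j$ or $n$.

\subsubsection{The branching process}

Each $a\in\PP^{d-1}(R_j)$ has $A$ lifts $a'\in\PP^{d-1}(R_{j+1})$. Given $\calF_j$, the tubes $\tau_{a'}$ are independent, and $\tau_{a'}$ is uniform among the $A$ tubes of direction $a'$ that partition $\tau_a$. So for fixed $x\in R^d$, the sequence $(Z_j(x))_{j\geq1}$ is a Galton--Watson process with offspring law $\mathrm{Bin}(A,1/A)$, and $Z_1(x)$ has law $\mathrm{Bin}(P,1/A)$. One individual has descendants after $m$ generations with probability $u_m$. Hence
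\begin{equation}\label{eq:cond}
\E[X_n\mid\calF_j]=\int\big(1-(1-u_{n-j})^{Z_j}\big)\,d\mu\qquad(1\leq j\leq n).
\end{equation}
We also have
\[
\E\big[(1+z)^{Z_{j+1}(x)}\big]=\sum_{s\geq0}\E\binom{Z_j(x)}s\big((1+z/A)^A-1\big)^s .
\]
So $\E\binom{Z_{j+1}(x)}{p+1}-\E\binom{Z_j(x)}{p+1}$ is a fixed linear combination of the $\E\binom{Z_j(x)}s$ with $1\leq s\leq p$. By induction on $p\in\N$,
\begin{equation}\label{eq:mom}
\E\big[Z_j(x)^{p+1}\big]\leq C_p\,j^p .
\end{equation}

For $\psi:\N\to\R$, define the martingale difference
\[
\Delta_j(\psi)=\int\psi(Z_j)\,d\mu-\E\Big[\int\psi(Z_j)\,d\mu\Bigm|\calF_{j-1}\Big].
\]

\begin{lem}\label{lem:ES}
Let $p\geq1$ be an integer. If $|\psi(z+1)-\psi(z)|\leq\eta z^p$ for all $z\in\N$, then $\|\Delta_j(\psi)\|_2\leq C_p\,\eta\,j^pA^{-j/2}$.
\end{lem}

\begin{proof}
We use the Efron--Stein inequality \cite[Theorem~3.1]{BLM}: if $\Phi$ is a function of independent variables and $\Phi_a$ does not depend on the $a$-th one, then $\Var\Phi\leq\sum_a\E(\Phi-\Phi_a)^2$. Apply it conditionally on $\calF_{j-1}$, with the variables $g_j(a)$, to $\Phi=\int\psi(Z_j)$ and $\Phi_a=\int\psi(Z_j-\mathbf 1_{\tau_a})$. By Cauchy--Schwarz,
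\[
\sum_a(\Phi-\Phi_a)^2\leq\eta^2\sum_a\Big(\int_{\tau_a}Z_j^p\Big)^2\leq\eta^2A^{-j}\int Z_j^{2p+1}.
\]
Take expectations and use \eqref{eq:mom}.
\end{proof}

\subsubsection{Intersections of two tubes}

Write $\Delta_{j,s}=\Delta_j(z\mapsto\binom zs)$. Clearly $\Delta_{j,1}=0$.

\begin{lem}\label{lem:pairs}
For all $d\geq2$,
\[
\sum_{j\geq1}\E[\Delta_{j,2}^2]=\frac{\Theta^2(1-q^{2-d})}{2(q^d-1)} .
\]
In particular, if $d=2$ then $\Delta_{j,2}=0$ for all $j$.
\end{lem}

\begin{proof}
The integral $\int\binom{Z_j}2$ is the sum of $\mu(\tau_a\cap\tau_{a'})$ over unordered pairs of distinct points of $\PP^{d-1}(R_j)$. Take such a pair, at distance $q^{-v}$ with $0\leq v<j$. Then $a'=a+\pi^ve$, where $a$ and $e$ are independent modulo $\pi$. So $V=R_ja+R_ja'$ equals $R_ja\oplus\pi^vR_je$. The two tubes meet if and only if $f(a)-f(a')\in V$ modulo $\pi^j$, and their intersection then has measure $q^{v-jd}$.

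Put $\theta=q^{2-d}$. The difference $f(a)-f(a')$ is uniform in $\pi^vR_j^d$, and $V\cap\pi^vR_j^d$ has $q^{2(j-v)}$ elements. So the tubes meet with probability $\theta^{j-v}$. Given $\calF_{j-1}$, the difference is uniform in a coset of $\pi^{j-1}R_j^d$, a group that meets $V$ in $q^2$ elements. So the conditional probability is $0$ or $\theta$. The expected conditional variance of $\mu(\tau_a\cap\tau_{a'})$ is therefore $q^{2v-2jd}(1-\theta)\theta^{j-v}$.

Given $\calF_{j-1}$, the intersection measure depends only on $g_j(a)-g_j(a')$ modulo $\pi$. These differences are pairwise independent as the pair varies, so the conditional variances add up. For $j=v+i$, the number of pairs at distance $q^{-v}$ is $\frac12N_vA^{2(i-1)}$, where $N_0=P(P-1)$ and $N_v=P(A-1)A^v$ for $v\geq1$. Hence
\[
\sum_j\E[\Delta_{j,2}^2]=\frac{1-\theta}{2A^2}\sum_{v\geq0}N_vA^{-2v}\sum_{i\geq1}q^{-di}
=\frac{1-\theta}{2A^2}\cdot\frac{P^2}{q^d-1}.\qedhere
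\]
\end{proof}

\subsubsection{Summing the martingale}

\begin{proof}[Proof of Theorem~\ref{theo:law}]
By Lemma~\ref{lem:ES}, $\|\Delta_{j,\kappa}\|_2\leq Cj^{\kappa-1}A^{-j/2}$. So the series
\[
W=(-1)^{\kappa+1}\sum_{j\geq1}\Delta_{j,\kappa}
\]
converges in $L^2$. Its terms are centred and orthogonal. For $d\geq3$, Lemma~\ref{lem:pairs} gives the stated variance, which is positive. For $d=2$, the quantity $q^2\int\binom{Z_1}3$ counts the concurrent triples among $q+1\geq3$ random lines of $k^2$, one in each direction. This number is not constant, so $\Delta_{1,3}\neq0$ and $\Var W>0$.

For $u\in[0,1]$, put $\psi_u(z)=1-(1-u)^z$. By \eqref{eq:cond},
\[
X_n-\E[X_n]=\sum_{j=1}^n\Delta_j(\psi_{u_{n-j}}).
\]
Write $\psi_u(z)=\sum_{s=1}^\kappa(-1)^{s+1}u^s\binom zs+\chi_u(z)$. Taylor's formula gives
\[
|\chi_u(z+1)-\chi_u(z)|=u\,\Big|(1-u)^z-\sum_{s=0}^{\kappa-1}(-u)^s\binom zs\Big|\leq u^{\kappa+1}z^\kappa .
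\]
We know that $\Delta_{j,s}=0$ for $1\leq s<\kappa$. So Lemma~\ref{lem:ES} yields
\[
\big\|\Delta_j(\psi_u)-(-1)^{\kappa+1}u^\kappa\Delta_{j,\kappa}\big\|_2\leq Cu^{\kappa+1}j^\kappa A^{-j/2}.
\]
The recurrence implies $0\leq u_m-u_{m+1}\leq u_m^2$, whence $0\leq u_{n-j}^\kappa-u_n^\kappa\leq\kappa j\,u_{n-j}^{\kappa+1}$. By \eqref{eq:caruso}, $u_{n-j}\leq C/(n-j+1)\leq C(j+1)/n$. Combining these estimates,
\[
\big\|X_n-\E[X_n]-u_n^\kappa W\big\|_2\leq C\sum_{j\leq n}u_{n-j}^{\kappa+1}j^\kappa A^{-j/2}+Cu_n^\kappa\sum_{j>n}j^{\kappa-1}A^{-j/2}=O(n^{-\kappa-1}).
\]
It remains to divide by $u_n^\kappa$, which has order $n^{-\kappa}$.
\end{proof}

\section{Comparison with numerical simulations}\label{sec:numeric}

Caruso \cite[\S4.1]{Car} observed that the standard deviation of $X_n$ seems to decay faster than its mean, and more visibly so for $d=2$ than for $d=3$. Theorem~\ref{theo:law} explains this: the orders are $n^{-3}$ and $n^{-2}$ respectively. For $K=\Q_2$ and $d=3$ our formula gives $\Var W=7/64$. The table compares the resulting leading term with his empirical values. The ratio increases from about $0.81$ to $0.89$, which is consistent with a relative error $O(1/n)$.
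\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{|c||c|c|c|c|}
\hline
n&3&5&7&9\\\hline
\text{empirical standard deviation}&0.0502&0.0286&0.0187&0.0132\\\hline
u_n^2\sqrt{7/64}&0.0617&0.0337&0.0214&0.0149\\\hline
\end{array}
\]

\appendix
\section{Appendix: Lubin--Tate series}\label{app}

We use the following results of Lubin and Tate \cite[Theorems 1 and 2]{LT}, valid for every non-archimedean local field. There are a commutative formal group law $F\in R[[T,T']]$ and, for each $c\in R$, an endomorphism $[c](T)=cT+\cdots\in R[[T]]$ of $F$, such that
\[
[1](T)=T,\qquad[\pi](T)=\pi T+T^q,\qquad[c+c']=F([c],[c']),\qquad[cc']=[c]\circ[c'].
\]
The roots of the polynomial $[\pi^n]$ generate a finite, totally ramified extension $K_n$ of $K$. Its ring of integers $\calO_n$ thus has residue field $k$. The roots lie in the maximal ideal of $\calO_n$ and form, under $F$ and the $[c]$, an $R$-module isomorphic to $R_n$. In other words, there is an injection $\lambda$ of $R_n$ into this maximal ideal such that
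\[
\lambda(b+ct)=F\big(\lambda(b),[c](\lambda(t))\big)\qquad(b,t\in R_n,\ c\in R).
\]

We finally check \eqref{eq:ord}. Since $\overline{[\pi]}=T^q$, and $\overline{[c]}$ has order $1$ when $c$ is a unit, $\overline{[c]}$ has order $q^{\val(c)}$ in general. The identities $F(T,0)=T$ and $F(0,T')=T'$ show that $F(T,T')-T$ is $T'$ times a unit of $R[[T,T']]$. So $[c]-[c']=F([c'],[c-c'])-[c']$ is a unit multiple of $[c-c']$, and \eqref{eq:ord} follows.

\end{document}
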